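\documentclass[a4paper]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage[british]{babel}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\numberwithin{equation}{subsection}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{remark*}{Remark}

\newcommand{\kk}{\mathbf{k}}
\renewcommand{\AA}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
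\newcommand{\DD}{\mathbf{D}}
\newcommand{\Xb}{\overline{X}}
\newcommand{\si}{\mathsf{i}}
\newcommand{\so}{\mathsf{o}}
\newcommand{\spp}{\mathsf{p}}
\newcommand{\ch}[1]{\langle #1\rangle}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\MF}{MF}
\DeclareMathOperator{\perf}{perf}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\tr}{tr}

\title[Homological mirror symmetry for symmetric products]{Homological mirror symmetry for symmetric products:\\ Punctured surfaces of arbitrary genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove homological mirror symmetry for all symmetric products of all punctured surfaces, over a field of characteristic $2$. In genus $g$, the wrapped Fukaya category is equivalent to the category of matrix factorisations of an explicit Landau--Ginzburg model, built from $g$ copies of a family of cubic curves acquiring a node. Adding a stop corresponds to partially compactifying the model.

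As a consequence, the bordered Heegaard Floer invariants of $3$-manifolds with boundary of any genus are matrix factorisations, and the Heegaard Floer homology of a closed $3$-manifold is a space of morphisms between two of them.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section*{Introduction}

Let $\Sigma$ be a compact connected oriented surface of genus $g\geq0$ with $b\geq1$ boundary components. Put
\[
n=2g+b-1,\qquad 1\leq d\leq n,\qquad m=n-d.
\]
Let $\kk$ be a field of characteristic $2$ and let $S\subset\PP^2\times\AA^1$ be the family of projective plane cubics
\[
y^2+xy=x^3+t .
\]
The surface $S$ is smooth. The function $t\colon S\to\AA^1$ has a single critical point $s_0$, the node of the fibre $t=0$. Write $t_1,\dots,t_g$ for the resulting functions on $S^g$ and define
\[
Y=\{t_1\cdots t_g\,z_1\cdots z_b=v_1\cdots v_m\}\subset S^g\times\AA^b\times\AA^m,
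\qquad
W=t_1+\cdots+t_g+v_1+\cdots+v_m .
\]
The hypersurface $Y$ has a small resolution $X\to Y$ by a smooth algebraic space, and $W$ extends to a natural partial compactification $\Xb\supset X$, see \S\ref{subsec:LG}. For example, if $m=1$ then no resolution is needed and
\[
X=S^g\times\AA^b,\qquad W=t_1+\cdots+t_g+t_1\cdots t_g\,z_1\cdots z_b .
\]

We show that $(X,W)$ is mirror to the symmetric product $\Sym^d(\Sigma)$. The Fukaya categories of this manifold have been studied from three directions.

\begin{enumerate}[label=(\Alph*)]
\item \textbf{Heegaard Floer theory.} Lipshitz, Ozsv\'ath and Thurston \cite{LOT18} assign a strands algebra to a surface, and a module over it to each $3$-manifold bounding the surface. Auroux \cite{Aur10a,Aur10b} showed that strands algebras describe the partially wrapped Fukaya categories of symmetric products. A Heegaard splitting of genus $g$ involves $\Sym^g$ of a surface of genus $g$, so the case relevant to closed $3$-manifolds is that of large genus and large $d$.

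\item \textbf{Gluing.} Dyckerhoff, Jasso and Lekili \cite{DJL21} identified the categories attached to a disk with the derived categories of the higher Auslander algebras of type $\AA$. They proposed to compute the categories attached to other surfaces by gluing. Gluing theorems along intervals are due to Douglas--Manolescu \cite{DM14} and Manion--Rouquier \cite{MR20} in algebraic form, and to Dai \cite{Dai25} (for $d=2$) and Shende--Zhou \cite{SZ26} in geometric form. The last authors express the result through the totalisations of categorical complexes of Christ, Dyckerhoff and Walde \cite{CDW23}.

\item \textbf{Mirror symmetry.} For $d=1$ mirrors are known in every genus, see for example \cite{AAEKO13,LPe12,LP18,PS19}. For $d>1$ and $g=0$, Lekili and Polishchuk proved homological mirror symmetry for the higher-dimensional pairs of pants ($d=b-2$) in \cite{LP20} and for symmetric squares in \cite{LP21}, where they also formulate a conjecture for all $d$. To our knowledge, no mirror theorem for these wrapped categories was available when $g\geq1$ and $d\geq2$. In this range the first Chern class is not torsion, so that the Fukaya category has no $\ZZ$-grading, and the formality arguments of \cite{DJL21,LP20,LP21} do not apply.
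\end{enumerate}

\subsection*{Our results}

For $p\in\partial\Sigma$ we write $\W(\Sym^d(\Sigma),p)$ for the partially wrapped Fukaya category with stop $\{p\}\times\Sym^{d-1}(\Sigma)$, and $\W(\Sym^d(\Sigma))$ for the fully wrapped one. Both vanish if $d>n$.

\begin{theorem*}[Theorem \ref{thm:main}]
For all $g\geq0$, $b\geq1$ and $1\leq d\leq n$ there are quasi-equivalences of $\ZZ/2$-graded idempotent-complete triangulated $A_\infty$-categories
\[
\W(\Sym^d(\Sigma),p)\simeq\MF(\Xb,W)
\qquad\text{and}\qquad
\W(\Sym^d(\Sigma))\simeq\MF(X,W).
\]
They identify the removal of the stop with the restriction from $\Xb$ to $X$.
\end{theorem*}

For $b=1$ and $d=g$ the first category is the one which bordered Heegaard Floer theory attaches to a closed surface of genus $g$. We deduce that $\widehat{HF}$ of any closed $3$-manifold is a space of morphisms between matrix factorisations on a blow-up of $S^g\times\AA^g$ (Corollary~\ref{cor:HF}).

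The second equivalence has purely symplectic consequences. If $g\geq1$, then $\W(\Sym^d(\Sigma))$ is non-zero precisely when $d\leq-\chi(\Sigma)$ (Corollary~\ref{cor:nonzero}). If $g\geq2$, then the last non-zero category does not depend on the genus (Corollary~\ref{cor:top}):
\[
\W(\Sym^{-\chi(\Sigma)}(\Sigma))\simeq\perf(\kk[z_1,\dots,z_b]).
\]

The proof of the theorem has three steps. First, we cut the strands algebra of $\Sigma$ into small pieces, which we call \emph{tiles}. There is one for each handle and one for each boundary component without a stop. Secondly, we attach a tile to a normal crossing divisor with ordered branches, and we prove that the tile of a handle is that of the nodal cubic in $(S,t)$. This step replaces formality by a rigidity statement. It turns the strands algebra into a category of matrix factorisations on the strata of a divisor in $S^g\times\AA^{b-1}$. Thirdly, we identify the latter category with $\MF(\Xb,W)$ by means of explicit complexes of sheaves on $\Xb$.

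\begin{remark*}
Several ideas are borrowed. Proving a statement with a stop and then localising is the method of \cite{LP18,LP20,LP21}. The local model of the resolution $X\to Y$ is the toric variety of \cite{LP21}, which was inspired by \cite{AAK16}. It enters the mirrors of \cite{LP21} in a different way, and we do not compare the two models in genus $0$. Tiles are an elementary version of the decompositions in \cite{DM14,Mat19,MR20}, and the tile of a divisor is analogous to the categorical intersection complex of \cite{CDW23}. The relation between the torus algebra and a nodal cubic is of the kind found in \cite{BD11,LP18}. We prove what we need about these constructions directly.
\end{remark*}

\subsection*{Future work}

We work in characteristic $2$ because this is the setting of Auroux's computation. We expect the theorem to hold in every characteristic, after deleting the second singular fibre of $S$ and choosing signs, but we do not prove this. The equations defining $Y$ and $W$ also make sense for $b=0$. It is natural to ask whether, after inserting Novikov parameters, they describe the symmetric products of closed surfaces.

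\subsection*{Conventions}

The field $\kk$ has characteristic $2$. Differential graded (dg) and $A_\infty$-categories are $\ZZ/2$-graded. Morphisms are composed from left to right, as is customary for strand diagrams. We write $(-)^*$ for the $\kk$-linear dual. Functors between derived categories are derived.

\section{Preliminaries}

\subsection{Fukaya categories of symmetric products}

Our Fukaya categories are those of \cite{Aur10a,Aur10b}, graded by orientations and completed under cones and direct summands. We use them only through Theorems \ref{thm:Auroux} and \ref{thm:removal}, which are also the starting point of \cite[\S1.1]{DJL21} and \cite{LP20}.

\subsubsection{Strand diagrams}

Fix a finite set of stops $\mathbf{p}\subset\partial\Sigma$ and disjoint oriented arcs $L_1,L_2,\dots$ with endpoints in $\partial\Sigma\setminus\mathbf{p}$. For a set $I$ of $d$ indices put $L_I=\prod_{i\in I}L_i$. A \emph{chord} is a non-constant path in $\partial\Sigma\setminus\mathbf{p}$ which follows the Reeb flow and joins two endpoints of arcs.

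A \emph{strand diagram} from $I$ to $J$ consists of a bijection $\sigma\colon I\to J$ and, for each $i\in I$, either a chord from $L_i$ to $L_{\sigma(i)}$ or, if $\sigma(i)=i$, the identity of $L_i$. In the last case the arc is \emph{stationary}, and it stands for the sum of the horizontal strands at its two endpoints. The product is concatenation, and the differential is the sum of the resolutions of a crossing. Diagrams in which two strands cross twice are set to zero. The degree is the parity of the corresponding intersection point, that is, the number of inversions of $\sigma$ plus the number of chord ends at terminal points of arcs.

\begin{theorem}[{Auroux \cite[Theorem 1 and Proposition 11]{Aur10a}}]\label{thm:Auroux}
Suppose that the arcs cut $\Sigma$ into disks, each containing exactly one stop. Then the objects $L_I$ generate $\W(\Sym^d(\Sigma),\mathbf{p})$, and the full subcategory which they span is quasi-equivalent to the dg category of strand diagrams.
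\end{theorem}

\begin{theorem}[Stop removal \cite{Aur10b,GPS24,Syl19}]\label{thm:removal}
Let $\tau_p$ be a small arc cutting off a stop $p\in\mathbf{p}$. Up to idempotent completion, $\W(\Sym^d(\Sigma),\mathbf{p}\setminus\{p\})$ is the quotient of $\W(\Sym^d(\Sigma),\mathbf{p})$ by the image of the Orlov functor. This image is generated by the objects $\tau_p\times L_J$ with $|J|=d-1$, where the arcs are as in Theorem \ref{thm:Auroux} and are disjoint from $\tau_p$.
\end{theorem}

\subsubsection{The standard arcs}

Present $\Sigma$ as the boundary connected sum of $g$ one-holed tori followed by $b-1$ annuli, with the stop $p$ on the common boundary circle. In each torus choose arcs $\alpha$ and $\beta$ whose endpoints occur in the order $\alpha,\beta,\alpha,\beta$, initial points first. In each annulus choose an arc from the outer to the inner circle. These $n$ arcs cut $\Sigma$ into a disk. We draw the complement of $p$ in its circle as a vertical interval along which chords go upwards, and we number the arcs from bottom to top.

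\begin{notation}
Let $A_d$ be the dg category of strand diagrams between $d$-element sets of standard arcs, so that $\W(\Sym^d(\Sigma),p)\simeq\perf(A_d)$. For $|I|=d$ and $|J|=d-1$, let $F_d(I,J)$ be the complex of diagrams in which one strand leaves the interval at the top and the others end on $J$.
\end{notation}

\begin{lemma}\label{lem:linking}
The object $\tau_p\times L_J$ represents the $A_d$-module $F_d(-,J)$.
\end{lemma}

\begin{proof}
Add a stop $p'$ at the bottom of the interval. The standard arcs together with $\tau_p$ satisfy the hypothesis of Theorem \ref{thm:Auroux} for $\{p,p'\}$. One endpoint of $\tau_p$ lies at the top of the interval and the other lies between the stops, so the claim holds in the presence of $p'$. The standard arcs are disjoint from $\tau_{p'}$, and no chord leads from them to $\tau_{p'}$. Hence $L_I$ is left orthogonal to every product with a factor $\tau_{p'}$. By Theorem \ref{thm:removal}, removing $p'$ does not change $\hom(L_I,-)$.
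\end{proof}

\subsection{Factorisations}

Let $X$ be a smooth separated scheme of finite type and $W$ a function on it. A \emph{factorisation} is a $\ZZ/2$-graded quasi-coherent sheaf with an odd endomorphism $\delta$ such that $\delta^2=W$. It is a \emph{matrix factorisation} if it is locally free of finite rank. We write $\DD(X,W)$ for the coderived dg category of factorisations and $\MF(X,W)$ for its subcategory of compact objects. We allow $W=0$. The following facts are standard \cite{BDFIK16,EP15,Orl04}.
\begin{itemize}
\item Totalisations of bounded exact complexes of factorisations vanish. Morphisms are computed by finite resolutions by factorisations with injective components.
\item Coherent factorisations are compact. If $X$ is affine, matrix factorisations generate $\DD(X,W)$.
\item Pull-backs, push-forwards and tensor products with complexes of sheaves are defined, and satisfy flat base change and the projection formula. For a closed immersion $\iota$ of smooth schemes, the right adjoint $\iota^!$ of $\iota_*$ differs from $\iota^*$ by a shifted line bundle.
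\item If $W$ has no critical point, then $\DD(X,W)=0$. If $W^{-1}(0)$ is a divisor, the structure sheaf of a singular point of it is a non-zero object.
\end{itemize}

Along an \'etale morphism $U'\to U$ of affine schemes, every object is a direct summand of the pull-back of its push-forward. Hence $\DD(U',W)$ is the category of $\OO(U')$-modules in $\DD(U,W)$, and $\DD$ satisfies \'etale descent \cite{Toe12}. We use descent to define $\DD(X,W)$ when $X$ is a smooth separated algebraic space of finite type. An object is then compact if and only if it is so locally.

\begin{lemma}\label{lem:support}
Let $G\in\DD(X,W)$.
\begin{enumerate}
\item If $G$ restricts to zero on each of finitely many smooth divisors, then $G$ is the push-forward of its restriction to the complement of their union.
\item Let $f_1,\dots,f_c$ be functions vanishing at all critical points of $W$. If the tensor product of $G$ with their Koszul complex is zero, then $G=0$.
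\item Let $\pi\colon X=B\times\AA^c\to B$ be the projection, and let $W$ be pulled back from $B$. If $\pi_*G=0$, then $G=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $G$ restricts to zero on a divisor $\Delta$, then all maps in $G\to G(\Delta)\to G(2\Delta)\to\cdots$ are invertible, and (1) follows. In the same way, if the cone of $f_1$ on $G$ vanishes, then $G\simeq G[f_1^{-1}]=0$; this gives (2) by induction. For (3), the Koszul resolution of the diagonal of $\AA^c$ presents $G$ as an iterated cone of copies of $\pi^*\pi_*G$.
\end{proof}

\subsection{The Landau--Ginzburg models $X$ and $\Xb$}\label{subsec:LG}

\subsubsection{Charts}

Put
\[
M=S^g\times\AA^{b-1},\qquad w=t_1+\cdots+t_g,\qquad f=t_1\cdots t_g\,z_1\cdots z_{b-1}.
\]
The divisor $D=\{f=0\}$ has normal crossings. We order its local branches first by the factors of $M$, and then by a fixed order of the two branches at $s_0$.

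A \emph{chart} is an \'etale morphism $U\to M$ from an affine scheme, together with a smooth morphism $(x_1,\dots,x_r)\colon U\to\AA^r$. We require that $D$ pulls back to the union of the divisors $D_i=\{x_i=0\}$, and that at each point their numbering agrees with the order of the branches. The same definition applies to each factor of $M$. For example,
\begin{equation}\label{eq:U0}
u^2+u=x,\quad u\neq1,\qquad x_1=y+ux,\qquad x_2=y+(u+1)x
\end{equation}
defines a chart $U_0$ of $S$ on which $t=x_1x_2$ and which has exactly one point above $s_0$.

Charts cover $M$, and locally two of them give the same list of divisors once the empty ones are deleted. All constructions below commute with \'etale base change and are unaffected by such deletions, so they descend to $M$. For instance, the schemes $\coprod_{|h|=k}D_h$, where $D_h=\bigcap_{i\in h}D_i$, descend to a smooth scheme $M^{[k]}$ finite over $M$. We have
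\[
S^{[0]}=S,\qquad S^{[1]}=\PP^1,\qquad S^{[2]}=\{s_0\},\qquad (\AA^1)^{[0]}=\AA^1,\qquad(\AA^1)^{[1]}=\{0\},
\]
and the components of $M^{[k]}$ are products of these.

\subsubsection{Staircases}

\begin{definition}
For a chart $U$, let $\Xb_U$ be the normalised blow-up of $U\times\AA^m$ along the product of the ideals
\[
(x_1\cdots x_i,\ v_1\cdots v_j),\qquad 1\leq i\leq r,\quad 1\leq j\leq m.
\]
These schemes descend to an algebraic space $\Xb$, proper over $M\times\AA^m$. We write $\pi\colon\Xb\to M$ for the projection and put $W=w+v_1+\cdots+v_m$. The open subspace $X\subset\Xb$ is the locus where $z_b=v_1\cdots v_m/f$ is regular.
\end{definition}

The scheme $\Xb_U$ is pulled back from the toric case $U=\AA^r$. There, the maximal cones of the fan correspond to the shuffles of the two chains of monomials $x_1\cdots x_i$ and $v_1\cdots v_j$. The ratios of successive monomials in a shuffle, starting from $1$, are coordinates on the corresponding affine piece.

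We record this as follows. Put $N=r+1$. A \emph{staircase} is a path of cells from $(1,1)$ to $(N,m+1)$ in which each step increases either the row or the column by one. Its affine piece has a coordinate $y_{ij}$ for each of its cells except the last, and
\[
x_i=\prod_j y_{ij}\quad(i\leq r),\qquad v_j=\prod_i y_{ij}\quad(j\leq m).
\]
Thus $\Xb$ is smooth. The divisors $D_{ij}=\{y_{ij}=0\}$ have simple normal crossings, and
\begin{equation}\label{eq:divisors}
\pi^*D_i=\sum_jD_{ij},\qquad \operatorname{div}(v_j)=\sum_iD_{ij},\qquad
D_{ij}\cap D_{i'j'}=\emptyset\quad\text{if } i<i'\text{ and }j>j'.
\end{equation}
The complement of $X_U$ is $\bigcup_{i\leq r}D_{i,m+1}$. The morphism $X\to Y$ is proper and birational. It contracts none of the remaining divisors $D_{ij}$, so it is a small resolution. When forming intersections we use the conventions $D_N=U$ and $D_{N,m+1}=\Xb_U$.

\begin{lemma}\label{lem:strata}
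Let $1\leq l_1\leq u_1\leq l_2\leq\cdots\leq u_m\leq l_{m+1}\leq u_{m+1}=N$, and put
\[
Z=\bigcap_{j=1}^{m+1}D_{l_jj}\cap D_{u_jj},\qquad B=\bigcap_{j=1}^{m+1}D_{l_j}\cap D_{u_j},\qquad \Theta_j=\sum_{i>u_j}D_{ij}|_Z .
\]
Then $Z=C_1\times_B\cdots\times_BC_m$ for flat proper $B$-schemes $C_j$ with the following properties.
\begin{enumerate}
\item If $u_j=l_{j+1}$, then $C_j=B$ and $\Theta_j$ is empty.
\item If $u_j<l_{j+1}$, then $\Theta_j$ is pulled back from $C_j$, where its complement is $B\times\AA^1$. The derived push-forwards of $\OO_{C_j}$ and $\OO_{C_j}(-\Theta_j)$ to $B$ are $\OO_B$ and $0$.
\item For $i<l_j$ the divisor $D_{ij}|_Z$ is pulled back from $C_{j-1}$, where $C_0=B$. For $l_j<i<u_j$ it is the pull-back of $D_i|_B$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $U=\AA^r$. Mark the cells $(l_j,j)$ and $(u_j,j)$. The affine pieces which meet $Z$ are those whose staircase contains all marked cells. Such a staircase is determined by the rows $a_j\in[u_j,l_{j+1}]$ in which it passes from column $j$ to column $j+1$. Call its cells strictly between $(u_j,j)$ and $(l_{j+1},j+1)$ the $j$-th \emph{segment}. An unmarked cell outside the segments is alone in its row $i$, and its coordinate is $x_i$.

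Replacing $a_j$ by $a_j+1$ inverts the coordinate of one corner cell and multiplies the coordinates of its two neighbours by it. These neighbours are marked or lie in the same segment. On $Z$, therefore, only the coordinates of the $j$-th segment change. We obtain the product decomposition, with $C_j$ glued from the possible $j$-th segments, as well as (1) and (3). Locally $C_j\to B$ is a projection or a base change of $(y,y')\mapsto yy'$, so it is flat. It is proper because $Z$ lies over $v=0$.

Suppose that $u_j<l_{j+1}$, and let $c=x_1\cdots x_{u_j}/v_1\cdots v_j$. If $a_j=u_j$ then $c=y_{u_j,j+1}$, and otherwise $c^{-1}=\prod_{u_j<i\leq a_j}y_{ij}$. Hence $c$ defines a proper birational toric morphism $C_j\to B\times\PP^1$. It is an isomorphism over $B\times\AA^1$, and the divisor at infinity pulls back to $\Theta_j$. Such a morphism pushes $\OO$ forward to $\OO$, so (2) follows from the cohomology of $\OO$ and $\OO(-1)$ on $\PP^1$.
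\end{proof}

\section{Mirrors of symmetric products of punctured surfaces}

This section contains the proof of the main theorem. We decompose the strands algebra in \S\ref{subsec:tiles}, realise it on the strata $M^{[k]}$ in \S\ref{subsec:handle}, and pass from these strata to $\Xb$ in \S\ref{subsec:Phi}.

\subsection{The strands tile $\cS$}\label{subsec:tiles}

\begin{definition}
A \emph{tile} is a dg category $\HH$ in which every object has an integer \emph{level} and every morphism complex is a direct sum of subcomplexes $\HH^{\mu\nu}$ with $\mu,\nu\in\{0,1\}$. We require that $\HH^{\mu\nu}$ raises the level by $\mu-\nu$ and that bidegrees add under composition, so that composites with bidegree outside $\{0,1\}^2$ vanish. We write
\[
A=\HH^{00},\qquad E=\HH^{10},\qquad F=\HH^{01},\qquad T=\HH^{11}.
\]
Two tiles are \emph{equivalent} if they are joined by a zig-zag of quasi-isomorphisms which are bijective on objects and preserve this structure. The \emph{stack} $\HH*\HH'$ is the subcategory of $\HH\otimes\HH'$ with all objects and with
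\[
(\HH*\HH')^{\mu\nu}=\bigoplus_{\lambda\in\{0,1\}}\HH^{\mu\lambda}\otimes\HH'^{\lambda\nu}.
\]
It is a tile, in which levels are added.
\end{definition}

Stacking is associative and preserves equivalences. For tiles linear over a commutative ring $R$ we define $*_R$ using the ordinary tensor product over $R$.

\begin{remark}\label{rem:regrade}
In the part of an iterated stack with $\mu=0$, all other indices are differences of sums of levels. Thus, adding the first or the second index to the cohomological degree in one factor changes this part only by shifting objects.
\end{remark}

\begin{definition}
Let $x$ be an element of a commutative $\kk$-algebra $R$. The $R$-linear tile $\cP(R,x)$ has an \emph{occupied} object $1$ and a \emph{vacant} object $0$, of these levels. Its non-zero complexes are
\begin{gather*}
A(1,1)=R,\qquad A(0,0)=R/x,\qquad E(0,1)=(R/x)\,\si,\qquad F(1,0)=(R/x)\,\so,\\
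T(0,0)=(R/x)\,\si\so,\qquad T(1,1)=R\,\spp\oplus(R/x)\,\so\si .
\end{gather*}
Here $\si$ has degree $1$, the elements $\so$ and $\spp$ have degree $0$, and the only non-zero differential is $\partial\spp=\so\si$.
\end{definition}

Consider now one summand of $\Sigma$, with its arcs and its portion of the vertical interval. We allow strand diagrams in which $\mu\leq1$ strands enter from below and $\nu\leq1$ strands leave at the top; the same strand may do both. We set a diagram to zero if two of its chords \emph{overlap}, that is, share a segment of the interval. The result is a tile whose objects are the sets of arcs, with level their cardinality. In counting inversions, an entering strand starts below all arcs and a leaving strand ends above all arcs. For later convenience we add $\mu$ to the degree for an annulus, and $\mu+\nu$ for a torus.

The tile of an annulus is $\cP(\kk[z],z)$. Indeed, $z$ is the chord around the inner circle, $\si$ enters and ends on the arc, $\so$ starts on the arc and leaves, and $\spp$ passes the stationary arc. We denote the tile of a torus by $\cT$ and put
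\[
\cS=\cT^{*g}*\cP(\kk[z],z)^{*(b-1)} .
\]

\begin{proposition}\label{prop:cut}
After shifting objects, there are compatible quasi-isomorphisms from $A_d$ and $F_d$ to the parts of $\cS^{00}$ and $\cS^{01}$ whose source has level $d$.
\end{proposition}

\begin{proof}
The diagrams with an overlap span a dg ideal. We check that it is acyclic; compare \cite[Proposition 4.2]{LOT15}. Filter by the number of stationary arcs. The associated graded differential only resolves crossings of two chords. The complex therefore splits according to the stationary arcs, the chords on the inner circles, and the positions $a_1<a_2<\cdots$ and $a_1'<a_2'<\cdots$ at which chords on the interval start and end. Each summand is spanned by the permutations $\sigma$ with $a_i\leq a'_{\sigma(i)}-1$, and is the complex $\hom(\{a_i\},\{a'_i-1\})$ in the strands algebra of a disk. Its diagrams have an overlap exactly when $a_{i+1}\leq a'_i-1$ for some $i$. In that case it is the complex of a non-trivial Bruhat interval, and is acyclic by \cite[\S2.1.3]{DJL21}.

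Cutting the interval between the summands of $\Sigma$ identifies the diagrams without overlaps with a basis of $\cS$. In such a diagram every crossing involves a stationary arc, so the differential is computed in each summand separately. If a concatenation of two such diagrams has a double crossing, then it has an overlap. Hence products are also computed in each summand separately. Finally, two strands meet at most one common summand, so the number of inversions is additive. The claim about degrees follows from Remark \ref{rem:regrade}.
\end{proof}

\subsection{The embedding of $\cS$ into $\HH(M)$}\label{subsec:handle}

\subsubsection{The tile of a divisor}

For a chart $U$ with coordinate ring $R$, put
\[
Q=\cP(R,x_1)*_R\cdots*_R\cP(R,x_r).
\]
We label an object of $Q$ by its set $h\subseteq\{1,\dots,r\}$ of vacant factors. If $x_i$ is a unit, the vacant object of $\cP(R,x_i)$ is zero and this factor can be deleted.

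Let $\HH(U)$ be the following tile. Its objects of level $\dim U-k$ are the matrix factorisations $V=(V_h)$ of $w$ on $\coprod_{|h|=k}D_h$, and
\[
\HH(U)(V,V')=\bigoplus_{h,h'}V_h^\vee\otimes_RQ(h,h')\otimes_RV'_{h'} .
\]
The differential is the sum of those of the three factors. It squares to zero because the two contributions of $w$ cancel.

Fix a finite cover by charts of each factor of $M$. For $\AA^1$ we take $\AA^1$ itself, and for $S$ we take $U_0$ together with charts avoiding $s_0$. Give $M$ the product cover. We define $\HH(M)$, $\HH(S)$ and $\HH(\AA^1)$ as the homotopy limits of the tiles $\HH(U)$ over the \v{C}ech nerves, with potentials $w$, $t$ and $0$. Their morphism complexes are the derived global sections of the complexes above. On a product chart, the external tensor product identifies the morphism complexes with those of the stack of the factors. By the K\"unneth formula, it therefore defines a functor
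\begin{equation}\label{eq:Kunneth}
\HH(S)^{*g}*\HH(\AA^1)^{*(b-1)}\longrightarrow\HH(M)
\end{equation}
which is a quasi-isomorphism on all morphism complexes.

\begin{notation}
The \emph{standard objects} of $\HH(\AA^1)$ are the structure sheaves of $\AA^1$ and of $\{0\}$. They span the tile $\cP(\kk[z],z)$. The standard objects of $\HH(S)$ are
\[
\varnothing=\OO_{s_0},\qquad\alpha=\OO_{\PP^1},\qquad\beta=\OO_{\PP^1}(1),\qquad\omega,
\]
of levels $0,1,1,2$. On the chart $U_0$ of \eqref{eq:U0}, the object $\omega$ has an even basis vector $\kappa_0$ and an odd one $\kappa_1$, with
\[
\delta\kappa_0=x_1\kappa_1,\qquad\delta\kappa_1=x_2\kappa_0 .
\]
It is contractible away from the node, and we take it to be zero on the other charts. The standard objects of $\HH(M)$ are the external products of standard objects.
\end{notation}

\begin{theorem}\label{thm:strata}
The tile $\cS$ is equivalent to the full subcategory of $\HH(M)$ on the standard objects.
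\end{theorem}

By \eqref{eq:Kunneth} we only have to treat a single handle. We do so by characterising $\cT$.

\subsubsection{Rigidity of the tile of a handle}

Let $\Lambda$ be the torus algebra of \cite{LOT18}. It is the $8$-dimensional algebra with vertices $\alpha,\beta$, even arrows $\rho_1,\rho_3\colon\alpha\to\beta$, an odd arrow $\rho_2\colon\beta\to\alpha$, and relations $\rho_2\rho_1=\rho_3\rho_2=0$. We abbreviate $\rho_{23}=\rho_2\rho_3$ and $\rho_{123}=\rho_1\rho_2\rho_3$.

Let $P$ be the right $\Lambda$-module with one odd generator at $\alpha$, subject to being killed by $\rho_3$. Let $\Xi$ be the left dg module freely generated by $e_1,e_3$ at $\beta$ and $e_2,e_4$ at $\alpha$, with $e_1$ odd and
\begin{equation}\label{eq:Xi}
\partial e_1=0,\qquad\partial e_2=\rho_1e_1,\qquad\partial e_3=\rho_2e_2,\qquad\partial e_4=\rho_3e_3+\rho_{123}e_1 .
\end{equation}
The module $H^*\Xi$ is uniserial with basis $e_1,\rho_3e_1,\rho_{23}e_1,\rho_{123}e_1$. Up to shift, it is isomorphic to $P^*$.

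\begin{lemma}\label{lem:End}
A homogeneous derived endomorphism of $\Xi$ or of $P^*$ which is non-zero on cohomology is a non-zero multiple of the identity.
\end{lemma}

\begin{proof}
Filtering by the generators gives a spectral sequence converging to $H^*\End(\Xi)$, with first page
\[
H^*\Xi(\beta)\xrightarrow{\rho_1}H^*\Xi(\alpha)\xrightarrow{\rho_2}H^*\Xi(\beta)\xrightarrow{\rho_3}H^*\Xi(\alpha).
\]
Each term has dimension $2$ and each map has rank $1$. The cohomology is spanned by the identity and the odd class $e_4\mapsto\rho_{123}e_1$. Thus even endomorphisms are scalar, and odd ones vanish on $H^*\Xi$. Deleting the term $\rho_{123}e_1$ from \eqref{eq:Xi} gives a projective resolution of $H^*\Xi$, so the same computation applies to $P^*$.
\end{proof}

\begin{definition}
A \emph{handle tile} is a tile with objects $\varnothing,\alpha,\beta,\omega$ of levels $0,1,1,2$ which satisfies the following conditions. We write $T_1$ for the part of $T$ in level $1$.
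\begin{enumerate}[label=(H\arabic*)]
\item There is a quasi-isomorphism $\kk\times\Lambda\times\kk\to A$.
\item In the derived categories of $\Lambda$-modules, $E(\varnothing,-)\simeq P$ and $E(-,\omega)\simeq\Xi$.
\item There is an isomorphism $T_1\simeq\Lambda^*$ in the derived category of bimodules such that the products
\[
F(-,\varnothing)\otimes E(\varnothing,-)\to T_1\qquad\text{and}\qquad E(-,\omega)\otimes F(\omega,-)\to T_1,
\]
followed by evaluation at $1\in\Lambda$, are perfect pairings on cohomology.
\item The cohomology of each of $T(\varnothing,\varnothing)$ and $T(\omega,\omega)$ is one-dimensional, and is spanned by a product of classes of $E$ and $F$.
\end{enumerate}
\end{definition}

\begin{proposition}\label{prop:rigid}
Any two handle tiles are equivalent.
\end{proposition}

\begin{proof}
By (H1) we may replace $A$ by $\kk\times\Lambda\times\kk$. A tile with given $A$ amounts to three dg bimodules $E,F,T$ and a morphism
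\[
(E\otimes_AF)\oplus(F\otimes_AE)\longrightarrow T .
\]
There is no further associativity condition, since triple products of these bimodules vanish. Replacing $E$ and $F$ by cofibrant resolutions, or composing with a quasi-isomorphism $T\to T'$, gives an equivalent tile. Homotopic morphisms also give equivalent tiles, as one sees by replacing $T$ by its path object. Hence the equivalence class of the tile depends only on the isomorphism class of these data in the derived category of bimodules.

For a left module $C$ and a right module $C'$ with finite-dimensional cohomology, adjunction gives
\[
\RHom_{\Lambda\text{-}\Lambda}(C\otimes_\kk C',\Lambda^*)\simeq(C'\otimes^{\mathbb{L}}_\Lambda C)^*\simeq\RHom_\Lambda(C,C'^*).
\]
By (H2) and (H3) we may therefore identify $F(-,\varnothing)$ with $P^*$ and $F(\omega,-)$ with $\Xi^*$ so that both products into $T_1\simeq\Lambda^*$ are the tautological ones. By (H4), the two remaining products take values in shifts of $\kk$. They correspond to homogeneous endomorphisms of $P^*$ and of $\Xi$ which are non-zero on cohomology. By Lemma \ref{lem:End} the shifts are even and the endomorphisms are non-zero scalars. We remove these scalars by rescaling $T(\varnothing,\varnothing)$ and $T(\omega,\omega)$.
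\end{proof}

\begin{remark}\label{rem:socle}
The kernel in $H^*\Xi$ of the second pairing in (H3) is a submodule. Hence this pairing is perfect as soon as $H^*F(\omega,-)$ has dimension $4$ and some class pairs non-trivially with the generator $\rho_{123}e_1$ of the socle.
\end{remark}

\subsubsection{The torus and the nodal cubic}

\begin{proposition}\label{prop:torus}
The tile $\cT$ is a handle tile, with $\omega=\{\alpha,\beta\}$.
\end{proposition}

\begin{proof}
Number the endpoints $1,2,3,4$, and write $0$ and $5$ for the bottom and the top. We denote a diagram by the list of its chords. The level $1$ part of $A$ is $\Lambda$, with $\rho_1=\ch{12}$, $\rho_2=\ch{23}$ and $\rho_3=\ch{34}$. The complex $A(\omega,\omega)$ has as a basis the identity, the diagrams $\ch{13}$ and $\ch{24}$, and their differentials $\ch{12,23}$ and $\ch{23,34}$. This proves (H1).

The module $E(\varnothing,-)$ has basis $\ch{0s}$ for $1\leq s\leq4$, and is $P$. The module $E(-,\omega)$ has as a basis the four diagrams $e_s=\ch{0s}$, in which the other arc is stationary, together with
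\begin{gather*}
\rho_1e_1=\ch{01,12},\qquad\rho_2e_2=\ch{02,23},\qquad\rho_3e_3=\ch{03,34},\\
\rho_3e_1=\ch{01,34},\qquad\rho_{23}e_1=\ch{01,24},\qquad\rho_{123}e_1=\ch{01,14}.
\end{gather*}
Resolving crossings gives \eqref{eq:Xi}, and the last six diagrams are closed. The resulting map $\Xi\to E(-,\omega)$ is thus a quasi-isomorphism, which proves (H2). Reflecting the diagrams shows that $H^*F(\omega,-)$ has dimension $4$.

The complex $T_1$ has as a basis the ten diagrams $\ch{0s,s'5}$ with $1\leq s\leq s'\leq4$, and the two diagrams $\ch{05}$ with a stationary arc. The differentials of the latter are $\ch{01,15}+\ch{03,35}$ and $\ch{02,25}+\ch{04,45}$. Let $\tr$ be $1$ on each $\ch{0s,s5}$ and $0$ on the other diagrams. It vanishes on boundaries. For $s<s'$, the product of $\ch{0s,s'5}$ with a basis element of $\Lambda$, in either order, has non-zero trace exactly when this element is $\ch{ss'}$. Hence $\tr$ defines a quasi-isomorphism of bimodules $T_1\to\Lambda^*$. The bases $\ch{s5}$ and $\ch{0s}$ are dual under the first pairing in (H3). For the cycle $\varphi=\ch{45}\in F(\omega,\alpha)$ we have $\rho_{123}e_1\cdot\varphi=\ch{01,15}$. So (H3) follows from Remark \ref{rem:socle}.

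Finally, $T(\varnothing,\varnothing)$ is spanned by $\ch{05}=\ch{01}\ch{15}$. The complex $T(\omega,\omega)$ splits according to the union of the chords, which is $[0,2]\cup[4,5]$, $[0,1]\cup[3,5]$ or $[0,5]$. The first two summands consist of a diagram and its differential. In the third, each of the two arcs is either stationary or breaks the long strand at one of its two endpoints. This summand is the tensor square of the diagonal map $\kk\to\kk^2$. Its cohomology is spanned by any diagram without stationary arcs, for instance $\varphi\cdot\rho_{123}e_1=\ch{01,14,45}$. This proves (H4).
\end{proof}

\begin{proposition}\label{prop:cubic}
The standard objects of $\HH(S)$ span a handle tile.
\end{proposition}

\begin{proof}
Everything is defined over $\mathbb{F}_2$, and we work over this field. Let $0,\infty\in\PP^1$ be the preimages of the node on the branches $D_2$ and $D_1$, respectively. The sheaves of morphisms among $\varnothing,\alpha,\beta$ have no higher cohomology, so we may use their global sections. Complexes of morphisms to or from $\omega$ are acyclic away from the node, so we may compute them on $U_0$.

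(H1). The cohomology of $\End(\omega)$ is $\kk$. For $V,V'\in\{\alpha,\beta\}$ we have
\[
A(V,V')=\Hom_{\PP^1}(V,V')\oplus\Hom(V_0,V'_\infty)\,(\so\otimes\si).
\]
Let $\rho_1$ and $\rho_3$ be the non-zero sections of $\OO(1)$ which vanish at $\infty$ and at $0$, respectively, and let $\rho_2=\so\otimes\si\in A(\beta,\alpha)$. This identifies the level $1$ part of $A$ with $\Lambda$. Trivialise $\alpha$ and $\beta$ near the node so that $\rho_1=x_2$ on $D_1$ and $\rho_3=x_1$ on $D_2$. The values $\rho_3(\infty)$ and $\rho_1(0)$ are non-zero, so they equal $1$.

(H2). We have $E(\varnothing,V)=V_0\,(\si\otimes1)\oplus V_\infty\,(\si\so\otimes\si)$, and this module is $P$. Next, put
\[
e_1=(\si\otimes1)\kappa_0,\qquad e_2=(\si\otimes1)\kappa_1,\qquad e_3=(\spp\otimes\si)\kappa_1,\qquad e_4=(\spp\otimes\si)\kappa_0,
\]
with sources $\beta,\alpha,\beta,\alpha$. Since $x_1$ kills $\si\otimes1$ and $x_2$ kills $\spp\otimes\si$, we find
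\[
\partial e_1=0,\quad\partial e_2=x_2(\si\otimes1)\kappa_0,\quad\partial e_3=(\so\si\otimes\si)\kappa_1,\quad
\partial e_4=x_1(\spp\otimes\si)\kappa_1+(\so\si\otimes\si)\kappa_0 .
\]
These are the equations \eqref{eq:Xi}. The complex $E(V,\omega)$ is the direct sum of $\omega|_{D_1}$ and the cone of $\omega|_{D_2}\to\omega|_{s_0}$, up to shifts. Its cohomology has basis $(\si\otimes1)\kappa_0$ and $(\so\si\otimes\si)\kappa_0$. These classes are $e_1,\rho_{23}e_1$ for $V=\beta$, and $\rho_3e_1,\rho_{123}e_1$ for $V=\alpha$. Hence $\Xi\to E(-,\omega)$ is a quasi-isomorphism. Exchanging the branches and dualising $\omega$ shows that $H^*F(\omega,-)$ has dimension $4$.

(H3). The complex $T(V,V')$ is
\[
\Big[\Hom_{\PP^1}(V,V')\to\Hom(V_0,V'_0)(\so\si\otimes\si\so)\oplus\Hom(V_\infty,V'_\infty)(\si\so\otimes\so\si)\Big]\oplus\Hom(V_\infty,V'_0)(\si\otimes\so),
\]
where the arrow is evaluation. For $V=V'$ let $\tr$ be the sum of the traces on $\End(V_0)$ and $\End(V_\infty)$, and zero on the other summands. It vanishes on boundaries, because a global endomorphism has the same trace at $0$ and $\infty$. It vanishes on commutators with $\Lambda$, because the two products of $\so\otimes\si$ and $\si\otimes\so$ are $\so\si\otimes\si\so$ and $\si\so\otimes\so\si$.

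The evaluation map is injective, and $\tr$ pairs its cokernel perfectly with $\Hom_{\PP^1}(V',V)$. It also pairs the last summand perfectly with $\Hom(V'_0,V_\infty)$. Thus $T_1\simeq\Lambda^*$. The complex $F(V,\varnothing)=V_0^*(\so\otimes\si\so)\oplus V_\infty^*(1\otimes\so)$ is dual to $E(\varnothing,V)$ under $\tr$.

Now consider the cycle $\varphi=\kappa_0^*(1\otimes\so)\in F(\omega,\alpha)$. The cycle $\rho_{123}e_1$ is supported at the node, so its products may be computed on $U_0$. We get $\rho_{123}e_1\cdot\varphi=\so\si\otimes\si\so$, which has trace $1$, and Remark \ref{rem:socle} applies.

(H4). The complex $T(\varnothing,\varnothing)$ is spanned by $(\si\otimes1)(\so\otimes\si\so)$. The subcomplex $\End(\omega)\,x_1x_2(\spp\otimes\spp)$ is quasi-isomorphic to $T(\omega,\omega)$, whose cohomology is therefore spanned by $x_1x_2(\spp\otimes\spp)$. Let $\epsilon,\theta\in\End(\omega)$ kill $\kappa_1$ and send $\kappa_0$ to $\kappa_0$ and $\kappa_1$, respectively. Then $\varphi\cdot\rho_{123}e_1=\epsilon(\so\si\otimes\so\si)$, and
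\[
\partial\big(\epsilon(\spp\otimes\so\si)+x_1\theta(\spp\otimes\spp)\big)=\epsilon(\so\si\otimes\so\si)+x_1x_2(\spp\otimes\spp).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:strata}]
By Propositions \ref{prop:rigid}, \ref{prop:torus} and \ref{prop:cubic}, the tile $\cT$ is equivalent to the tile of standard objects of $\HH(S)$. Stack these equivalences and apply \eqref{eq:Kunneth}.
\end{proof}

\begin{lemma}\label{lem:standard}
The standard objects of level $n-k$ generate $\DD(M^{[k]},w)$.
\end{lemma}

\begin{proof}
A component of $M^{[k]}$ has the form $S^a\times(\PP^1)^{a'}\times\AA^{a''}$, and the critical locus of $w$ on it is $C=\{s_0\}^a\times(\PP^1)^{a'}\times\AA^{a''}$. Let $G$ be right orthogonal to the standard objects. In $\DD(S,t)$ the sheaf $\OO_{s_0}$ is, up to shift, the cone of $x_2$ on $\omega$. Hence $G$ is right orthogonal to the line bundles on $C$ of degree $0$ or $1$ on each $\PP^1$. Beilinson's resolution of the diagonal and Lemma \ref{lem:support}(3) show that $G$ restricts to zero on $C$. Lemma \ref{lem:support}(2), applied locally, gives $G=0$.
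\end{proof}

\subsection{The functor $\Phi$}\label{subsec:Phi}

Throughout this subsection we fix a chart $U$ and keep the notation $N=r+1$.

\subsubsection{The complexes $\K_h$}

Let $\Delta=(\Delta_i)$ be an ordered simple normal crossing divisor. Let $T(\Delta_i)$ be the complex $\OO\to\OO_{\Delta_i}$ in degrees $0$ and $1$, which resolves $\OO(-\Delta_i)$. For $a'<a$ put
\[
G_\Delta(a)=\OO_{\Delta_a}\otimes\bigotimes_{i>a}T(\Delta_i),\qquad
q_\Delta(a,a')=\OO_{\Delta_{a'}}\otimes\bigotimes_{a'<i<a}T(\Delta_i)\otimes\OO_{\Delta_a}[-1],
\]
and put $q_\Delta(a,a)=\OO_{\Delta_a}$. By transversality, these tensor products agree with the derived ones. The inclusions $\OO_{\Delta_i}[-1]\subset T(\Delta_i)$ define associative products
\[
G_\Delta(a)\otimes q_\Delta(a,a')\to G_\Delta(a'),\qquad q_\Delta(a,a')\otimes q_\Delta(a',a'')\to q_\Delta(a,a'').
\]
We write $G_j$ and $q_j$ when $\Delta$ is the $j$-th column $(D_{ij})_i$, and $q$ when $\Delta=(D_i)_i$. For $(D_i)_i$ and for the last column there is no divisor with index $N$, and the corresponding tensor factor is omitted. For instance, $G_{m+1}(N)=\OO$ and $q_{m+1}(N,a)=G_{m+1}(a)$.

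\begin{notation}
An \emph{index} is a sequence $1\leq h_1\leq\cdots\leq h_{m+1}\leq N$. It is \emph{strict} if $h_1<\cdots<h_{m+1}$. Deleting the entry $N$, if present, identifies strict indices with the subsets of $\{1,\dots,r\}$ with $m$ or $m+1$ elements. For an index $h$ put
\[
D_h=\bigcap_jD_{h_j},\qquad Z_h=\bigcap_jD_{h_jj},\qquad\K_h=\bigotimes_{j=1}^{m+1}G_j(h_j).
\]
\end{notation}

The complex $\K_h$ consists of $\OO_{Z_h}$-modules and resolves a line bundle $\mathcal{L}_h$ on $Z_h$. The projection $\pi$ maps $Z_h$ to $D_h$. Moreover $W=w$ on $Z_h$, since every $v_j$ vanishes there. A matrix factorisation $V$ of $w$ on $D_h$ therefore gives a coherent factorisation
\[
\Phi_h(V)=\pi^*V\otimes_{\OO_{Z_h}}\K_h
\]
of $W$ on $\Xb_U$. We write $\Psi_h(G)=\pi_*(\iota_h^!G\otimes\mathcal{L}_h^{-1})$ for the right adjoint, where $\iota_h$ is the inclusion of $Z_h$.

Let $h$ and $h'$ be strict with $h_{m+1}=N$. From now on $Q(h,h')$ denotes the part with $\mu=0$. It has bidegree $(0,0)$ if $h'_{m+1}=N$ and $(0,1)$ otherwise. In it, the index $\lambda$ following the $i$-th factor of the stack equals $\#\{j\mid h'_j\leq i\}-\#\{j\mid h_j\leq i\}$. These numbers all lie in $\{0,1\}$ exactly when $h$ and $h'$ \emph{interlace}:
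\[
h'_1\leq h_1\leq h'_2\leq h_2\leq\cdots\leq h_m\leq h'_{m+1}.
\]
Otherwise $Q(h,h')=0$. If they interlace, reading off the factors gives
\begin{equation}\label{eq:Q}
Q(h,h')=\bigotimes_{j=1}^{m+1}q(h_j,h'_j),
\end{equation}
with ordinary tensor products over $\OO(U)$. Here the outer factors of $q(a,a')$ are generated by $\so$ and $\si$, and $T(D_i)$ is generated by $\spp$ and $\so\si$. If $h'_j<h_j=h'_{j+1}<h_{j+1}$, two adjacent outer factors combine to $\si\so$. Composition is the product in each factor of \eqref{eq:Q} if the source and the final target interlace, and is zero otherwise.

Since $D_{ij}\subseteq\pi^{-1}D_i$, there are multiplicative maps $\pi^*q\to q_j$. Together with \eqref{eq:Q} they define a chain map
\begin{equation}\label{eq:action}
Q(h,h')\longrightarrow\Hom(\K_h,\K_{h'}).
\end{equation}
These maps respect composition. The only case to check is a composite from $h$ to $h''$ with $h''_{j+1}<h_j$ for some $j$. But then $Z_h\cap Z_{h''}=\emptyset$ by \eqref{eq:divisors}, so every map $\K_h\to\K_{h''}$ vanishes. Tensoring \eqref{eq:action} with matrix factorisations, we obtain maps
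\[
\Phi\colon V^\vee\otimes Q(h,h')\otimes V'\longrightarrow\hom_{\DD(\Xb_U,W)}(\Phi_h(V),\Phi_{h'}(V'))
\]
compatible with composition and with restriction of charts.

\subsubsection{Full faithfulness}

\begin{proposition}\label{prop:ff}
For strict $h$ and $h'$ with $h_{m+1}=N$, the map $\Phi$ is a quasi-isomorphism.
\end{proposition}

\begin{proof}
We first show that \eqref{eq:action} induces a quasi-isomorphism
\begin{equation}\label{eq:coherent}
Q(h,h')\longrightarrow\RHom_{\Xb_U}(\K_h,\K_{h'})
\end{equation}
in the ordinary derived category of sheaves. Put $l_j=\min(h_j,h'_j)$ and $u_j=\max(h_j,h'_j)$. If $u_j>l_{j+1}$ for some $j$, then both sides vanish, the right-hand side by \eqref{eq:divisors}. Otherwise Lemma \ref{lem:strata} applies to $Z=Z_h\cap Z_{h'}$.

The right-hand side of \eqref{eq:coherent} is the derived global sections of the tensor product of the complexes $\mathcal{R}_j=\mathrm{R}\mathcal{H}om(G_j(h_j),G_j(h'_j))$. We have $\mathcal{R}_{m+1}=q_{m+1}(N,h'_{m+1})$. For $j\leq m$, the dual of $G_j(a)$ is $\OO_{D_{aj}}(\sum_{i\geq a}D_{ij})[-1]$. Put
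\[
\mathcal{N}_j=\OO_{D_{l_jj}\cap D_{u_jj}}\Big(\sum_{l_j\leq i\leq u_j}D_{ij}\Big)[-1]
\cong\OO_{D_{l_jj}\cap D_{u_jj}}\Big(-\sum_{i<l_j}D_{ij}-\sum_{i>u_j}D_{ij}\Big)[-1],
\]
where the isomorphism is given by $v_j$. There are three cases.
\begin{itemize}
\item If $h'_j<h_j$, the action map $q_j(h_j,h'_j)\to\mathcal{R}_j$ is a quasi-isomorphism. Indeed, it is a tensor product of maps indexed by the rows, and only the row $h_j$ needs comment. For $\Delta=D_{h_jj}$, the inclusion $\OO_\Delta[-1]\to T(\Delta)$ is the class of the extension $\OO(-\Delta)\to\OO\to\OO_\Delta$, and this class generates $\mathrm{R}\mathcal{H}om(\OO_\Delta,\OO(-\Delta))$.
\item If $h'_j=h_j$, the cone of the action map is $\mathcal{N}_j$.
\item If $h'_j>h_j$, then $\mathcal{R}_j\simeq\mathcal{N}_j$.
\end{itemize}
Thus $\bigotimes_j\mathcal{R}_j$ is an iterated extension of the complexes
\[
\mathcal{M}_J=\bigotimes_{j\in J}\mathcal{N}_j\otimes\bigotimes_{j\notin J}q_j(h_j,h'_j),
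\]
where $J\subseteq\{1,\dots,m\}$ satisfies $h'_j\geq h_j$ for $j\in J$ and $h'_j\leq h_j$ for $j\notin J$.

Suppose that $J$ is non-empty, with largest element $j$. Then $u_j=h'_j<h'_{j+1}=l_{j+1}$. The complex $\mathcal{M}_J$ is a shifted line bundle on $Z$. By Lemma \ref{lem:strata}, it is the tensor product of $\OO(-\Theta_j)$ with line bundles pulled back from $B$ and from the $C_{j'}$ with $j'<j$. Hence it has no cohomology.

The set $J=\emptyset$ occurs exactly when $h$ and $h'$ interlace. By Lemma \ref{lem:strata}(3) and \eqref{eq:Q}, the complex $\mathcal{M}_\emptyset$ is then the pull-back of $Q(h,h')$ along the flat morphism $Z\to B$. Since $\OO_Z$ pushes forward to $\OO_B$, the map $Q(h,h')\to\mathrm{R}\Gamma(\mathcal{M}_\emptyset)$ is a quasi-isomorphism. The map \eqref{eq:coherent} is its composite with the map induced by $\mathcal{M}_\emptyset\to\bigotimes_j\mathcal{R}_j$. So \eqref{eq:coherent} is a quasi-isomorphism in all cases.

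Now regard $\Phi_h(V)$ and $\Phi_{h'}(V')$ as bounded complexes of factorisations, with the $\ZZ$-gradings of $\K_h$ and $\K_{h'}$. Resolve the second by a bounded complex $\mathcal{I}$ of factorisations with injective components. Then $\Phi$ is the totalisation of a map
\[
V^\vee\otimes Q(h,h')\otimes V'\longrightarrow\Hom(\Phi_h(V),\mathcal{I})
\]
of bounded complexes of $\ZZ/2$-graded complexes. The modules underlying $V$ and $V'$ are direct summands of free modules of finite rank. By \eqref{eq:coherent}, the cone of this map is therefore exact in the bounded direction, and its totalisation is acyclic.
\end{proof}

\subsubsection{Generation}

\begin{proposition}\label{prop:gen}
Let $G\in\DD(\Xb_U,W)$ and $1\leq e\leq N$. Suppose that $\Psi_h(G)=0$ for all strict $h$ with $h_{m+1}=e$. Then $G$ restricts to zero on $D_{e,m+1}$. In particular, $G=0$ if $e=N$.
\end{proposition}

\begin{proof}
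All indices in this proof have last entry $e$. Given $j$, we write $h[a]$ for the sequence obtained from $h$ by replacing $h_j$ by $a$. The ideals $\OO(-\sum_{i>a}D_{ij})$ induce a filtration of $\OO/(v_j)$ whose subquotients are quasi-isomorphic to $G_j(1),\dots,G_j(N)$.

We first show that $\Psi_h(G)=0$ for every index, by induction on $\sum_jh_j$. If $h$ is not strict, choose $j\leq m$ with $h_j=h_{j+1}$. The complex $\bigotimes_{j'\neq j}G_{j'}(h_{j'})$ resolves a line bundle $\mathcal{L}$ on $Z'=\bigcap_{j'\neq j}D_{h_{j'}j'}$. The scheme $Z'$ still maps to $D_h$, and on it $W=w+v_j$ with $v_j$ a non-zero-divisor.

Let $V$ be a matrix factorisation on $D_h$. The factorisation $\pi^*V\otimes\mathcal{L}/(v_j)$ is zero in $\DD(Z',W)$, as it is isomorphic to the tensor product of $\pi^*V\otimes\mathcal{L}$ with the contractible factorisation $v_j=v_j\cdot1$. Consider its filtration from the previous paragraph. By \eqref{eq:divisors}, the $a$-th subquotient vanishes unless $h[a]$ is an index, which forces $a\leq h_{j+1}=h_j$. In that case it is $\Phi_{h[a]}(V|_{D_{h[a]}})$. So $\Phi_h(V)$ is an iterated cone of such objects with $a<h_j$, and $\hom(\Phi_h(V),G)$ is acyclic by induction. As $V$ is arbitrary, $\Psi_h(G)=0$.

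Next we show that $\iota_h^*G=0$ for every index, by descending induction on $\sum_jh_j$. Apply Lemma \ref{lem:strata} to $Z_h$. Each non-empty divisor $Z_h\cap D_{ij}$ with $i>h_j$ and $j\leq m$ lies in $Z_{h[i]}$, where $h[i]$ is an index. So $G$ restricts to zero on it. By Lemma \ref{lem:support}(1), the object $\iota_h^!G\otimes\mathcal{L}_h^{-1}$ is pushed forward from the complement of $\bigcup_j\Theta_j$, which is an affine space over $D_h$. Its push-forward to $D_h$ is $\Psi_h(G)=0$. Hence it vanishes by Lemma \ref{lem:support}(3).

Finally, let $G'$ be the restriction of $G$ to $D_{e,m+1}$. Its tensor product with the Koszul complex of $v_1,\dots,v_m$ is an iterated extension of twisted push-forwards of the objects $\iota_h^*G$, so it is zero. The vector field $v_j\,\partial/\partial v_j$ lifts to $\Xb_U$, is tangent to $D_{e,m+1}$, and sends $W$ to $v_j$. Thus every $v_j$ vanishes at the critical points of $W$ on $D_{e,m+1}$. Lemma \ref{lem:support}(2) gives $G'=0$.
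\end{proof}

\subsection{The quasi-equivalence $\W(\Sym^d(\Sigma))\simeq\MF(X,W)$}

\begin{theorem}\label{thm:main}
Let $g\geq0$, $b\geq1$ and $1\leq d\leq n$. There is a quasi-equivalence
\[
\W(\Sym^d(\Sigma),p)\simeq\MF(\Xb,W).
\]
Upon removing the stop and restricting to $X$, it induces a quasi-equivalence
\[
\W(\Sym^d(\Sigma))\simeq\MF(X,W).
\]
\end{theorem}

\begin{proof}
The objects of $\HH(M)$ of levels $d$ and $d-1$ live on $M^{[m]}$ and $M^{[m+1]}$. The construction $V\mapsto\bigoplus_h\Phi_h(V_h)$, with $h$ strict, is compatible with restriction of charts. Passing to the homotopy limit, we obtain an object $\Phi(V)\in\MF(\Xb,W)$ for each $V$ of these levels. We also obtain maps $\Phi$, compatible with composition, on the morphisms with $\mu=0$ whose source has level $d$. These are quasi-isomorphisms by Proposition \ref{prop:ff}.

Let $V_I$ be the standard object corresponding to a set $I$ of arcs under Theorem \ref{thm:strata}, shifted as in Proposition \ref{prop:cut}. By these two results, the objects $\Phi(V_I)$ with $|I|=d$ span a subcategory quasi-equivalent to $A_d$. Moreover, for $|J|=d-1$ the object $\Phi(V_J)$ represents the module $F_d(-,J)$ on this subcategory.

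Let $G\in\DD(\Xb,W)$. The formation of $\Psi_h$ commutes with \'etale base change. Hence the objects $\Psi_h(G)$, for strict $h$, descend to objects
\[
\Psi(G)\in\DD(M^{[m]},w)\qquad\text{and}\qquad\Psi'(G)\in\DD(M^{[m+1]},w)
\]
which represent $\hom(\Phi(-),G)$. If $G$ is right orthogonal to all $\Phi(V_I)$, then $\Psi(G)=0$ by Lemma \ref{lem:standard}. Proposition \ref{prop:gen} with $e=N$ then shows that $G$ vanishes on every chart. So the compact objects $\Phi(V_I)$ generate $\DD(\Xb,W)$, and
\[
\MF(\Xb,W)\simeq\perf(A_d)\simeq\W(\Sym^d(\Sigma),p).
\]

By Lemma \ref{lem:linking}, this equivalence identifies $\tau_p\times L_J$ with $\Phi(V_J)$. The latter object is supported on $\Xb\setminus X$, so it is left orthogonal to every push-forward from $X$. Conversely, suppose that $G$ is right orthogonal to all $\Phi(V_J)$. Then $\Psi'(G)=0$ by Lemma \ref{lem:standard}. By Proposition \ref{prop:gen}, on every chart $G$ restricts to zero on the divisors $D_{e,m+1}$ with $e\leq r$. By Lemma \ref{lem:support}(1), $G$ is pushed forward from $X$.

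Restriction therefore identifies $\DD(X,W)$ with the quotient of $\DD(\Xb,W)$ by the localising subcategory generated by the compact objects $\Phi(V_J)$. By \cite{Nee92}, the category $\MF(X,W)$ is the idempotent completion of the quotient of $\MF(\Xb,W)$ by these objects. Theorem \ref{thm:removal} identifies this with $\W(\Sym^d(\Sigma))$.
\end{proof}

\subsection{Examples}

Let $d=-\chi(\Sigma)=2g+b-2$, so that $m=1$ and $X=S^g\times\AA^b$. For $g=0$ the potential is $z_1\cdots z_b$, the familiar mirror of the pair of pants \cite{LP20}. For $g=1$ it is $t(1+z_1\cdots z_b)$. If moreover $b=1$, Kn\"orrer periodicity gives coherent sheaves on the nodal cubic, in agreement with \cite{LPe12}. In higher genus the answer stabilises.

\begin{corollary}\label{cor:top}
If $g\geq2$, then $\W(\Sym^{2g+b-2}(\Sigma))\simeq\perf(\kk[z_1,\dots,z_b])$, where the variables are even.
\end{corollary}

\begin{proof}
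The derivative of $W$ along the $a$-th copy of $S$ is $c_a\,dt_a$, where $c_a=1+z_1\cdots z_b\prod_{a'\neq a}t_{a'}$. Consider a critical point at which some $c_a$ vanishes. All $z_i$ and all $t_{a'}$ with $a'\neq a$ are then non-zero. For such an $a'$ we have $dt_{a'}\neq0$, so $c_{a'}=0$ and $t_a\neq0$ as well. This contradicts $\partial W/\partial z_1=0$. Hence the critical locus is $\{s_0\}^g\times\AA^b$.

The open set $c_1\neq0$ in $U_0^g\times\AA^b$ is an \'etale neighbourhood of this locus. On it, $W=c_1t_1+t_2+\cdots+t_g$ is a split non-degenerate quadratic form in normal coordinates. The claim follows from Kn\"orrer periodicity and Theorem \ref{thm:main}.
\end{proof}

\begin{corollary}\label{cor:nonzero}
Let $g\geq1$ and $d\geq1$. Then $\W(\Sym^d(\Sigma))\neq0$ if and only if $d\leq2g+b-2$.
\end{corollary}

\begin{proof}
For $d>n$ the set of generators in Theorem \ref{thm:Auroux} is empty. For $d=n$ we have $X=M\setminus D$, on which $W=w$ has no critical point. For $d<n$, choose a chart containing the point at which all $n$ branches of $D$ meet. Since $1\leq m\leq n$, some staircase passes through $(n+1,m)$ and has at least two cells in each of the first $m$ columns. At the origin of its affine piece, which lies in $X$, all $t_a$ and all $v_j$ vanish to order at least two. So $W^{-1}(0)$ is singular there, and $\MF(X,W)\neq0$.
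\end{proof}

\section{Matrix factorisations and Heegaard Floer homology}

\subsection{Bordered invariants}

Let $b=1$ and $d=g\geq1$. Then $m=g$, and $\Xb$ is a modification of $S^g\times\AA^g$. The category $A_g$ is the bordered algebra of the split pointed matched circle of genus $g$ \cite{LOT18}, which is isomorphic to its opposite.

Let $Y_1$ be a compact connected oriented $3$-manifold whose boundary is parametrised by the corresponding closed surface. An admissible Heegaard diagram presents its invariant $\widehat{CFD}(Y_1)$ as a finite twisted complex over $A_g$. Orienting the curves of the diagram gives it a $\ZZ/2$-grading \cite{HLW17}. For a second such manifold $Y_2$, Theorem 1 of \cite{LOT11} states that
\[
\widehat{HF}(-Y_1\cup_\partial Y_2)\cong H^*\hom\big(\widehat{CFD}(Y_1),\widehat{CFD}(Y_2)\big).
\]
Applying the first equivalence of Theorem \ref{thm:main} gives the following statement.

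\begin{corollary}\label{cor:HF}
Every such $3$-manifold $Y_1$ determines an object $\mathcal{E}(Y_1)$ of $\MF(\Xb,W)$, up to the choice of grading, and
\[
\widehat{HF}(-Y_1\cup_\partial Y_2;\kk)\cong H^*\hom_{\MF(\Xb,W)}\big(\mathcal{E}(Y_1),\mathcal{E}(Y_2)\big).
\]
In particular, this describes $\widehat{HF}$ of every closed oriented $3$-manifold with a Heegaard splitting of genus $g$.
\end{corollary}

\end{document}
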